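\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb{CP}^1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Amenability and reversibility]{Amenability and reversibility of semigroups of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a semigroup of complex rational functions containing a function of degree at least two is left (right) amenable if and only if it is left (right) reversible. If the semigroup contains a non-special function, then it is left amenable if and only if it lies in the centralizer of a non-special function. The main step is to show that a non-special function $A$ shares an iterate with a function $B$ of degree at least two whenever all the curves $A^{\circ n}(x)-B^{\circ n}(y)=0$ have a factor of genus zero or one. We also deduce that any two rational functions of degree at least two having orbits with infinite intersection share an iterate.
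\end{abstract}

\maketitle

\section{Introduction}

A semigroup $S$ is \emph{left amenable} if there is a mean $m$ on $\ell_\infty(S)$ such that $m(x\mapsto\varphi(sx))=m(\varphi)$ for all $s\in S$ and $\varphi\in \ell_\infty(S)$. Right amenability is defined symmetrically, and $S$ is \emph{amenable} if it has both properties (see \cite{day}, \cite{pat}). The simplest obstruction to amenability is algebraic. A left amenable semigroup is \emph{left reversible}, meaning that $aS\cap bS\neq\emptyset$ for all $a,b\in S$. Similarly, a right amenable semigroup is \emph{right reversible}, meaning that $Sa\cap Sb\neq\emptyset$ for all $a,b\in S$.

This paper concerns semigroups of non-constant complex rational functions under composition, whose amenability was first studied by Cabrera and Makienko \cite{cm1}. A function of degree $d\geq 2$ is called \emph{special} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. The term \emph{non-special} will always refer to a function of degree at least two. Pakovich \cite{amen} proved that, for semigroups of polynomials containing a non-special polynomial, reversibility on either side is equivalent to amenability on that side, and he described the semigroups in question. He obtained the ``left'' statement also for semigroups of \emph{tame} functions, that is, functions $A$ for which the diagonal is the only factor of genus at most one of the curve $A(x)-A(y)=0$.

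Afterwards, Bell, Huang, Peng, and Tucker \cite{bhpt} established a Tits alternative for finitely generated semigroups of rational functions. Cabrera and Makienko \cite{cm2} characterized the right amenable semigroups containing a non-special function, and Beaumont \cite{bea} showed that the centralizers of the iterates of a non-special function stabilize. These works leave open the description of left amenable semigroups outside the polynomial and tame cases, as well as the relation between reversibility and amenability (see the problem list \cite{conj}).

Our first result settles the latter question for every semigroup which does not consist of M\"obius transformations.

\begin{theorem}\label{t1}
Let $S$ be a semigroup of rational functions containing a function of degree at least two. Then $S$ is left amenable if and only if it is left reversible, and $S$ is right amenable if and only if it is right reversible.
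\end{theorem}

The assumption cannot be dropped, since a free group of M\"obius transformations of rank two is reversible on both sides and is not amenable.

For a rational function $R$ of degree at least two, we write $C(R)$ for the semigroup of rational functions commuting with $R$. We write $\overline S$ for the set of elements of $S$ of degree at least two. The next result removes the polynomiality and tameness assumptions from the characterizations of left amenable semigroups given in \cite{amen}.

\begin{theorem}\label{t2}
Let $S$ be a semigroup of rational functions containing a non-special function. Then the following conditions are equivalent.
\begin{enumerate}[label=\arabic*)]
\item $S$ is left reversible.
\item $S$ is left amenable.
\item $S$ is amenable.
\item $S\subseteq C(R)$ for some non-special rational function $R$.
\item Any two elements of $\overline S$ have a common iterate.
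\item $S$ is cancellative and has no free subsemigroup of rank two.
\end{enumerate}
\end{theorem}

Let $\mu_R$ be the measure of maximal entropy of $R$. Let $E(R)$ be the semigroup formed by the functions $Q$ of degree at least two with $\mu_Q=\mu_R$ and the M\"obius transformations preserving $\mu_R$. The ``right'' counterpart of Theorem \ref{t2} is as follows.

\begin{theorem}\label{t3}
Let $S$ be a semigroup of rational functions containing a non-special function $R$. Then the following conditions are equivalent.
\begin{enumerate}[label=\arabic*)]
\item $S$ is right reversible.
\item $S$ is right amenable.
\item $S\subseteq E(R)$.
\item $S$ has no free subsemigroup of rank two.
\end{enumerate}
\end{theorem}

The equivalence of the last three conditions is due to Cabrera and Makienko \cite{cm2}. What is new in Theorem \ref{t3} is that they follow from the first one.

As observed in \cite{amen}, if $A$ and $B$ lie in a left reversible semigroup, then each of the curves
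\begin{equation}\label{curves}
A^{\circ n}(x)-B^{\circ n}(y)=0,\qquad n\geq 1,
\end{equation}
has a factor of genus zero. Pairs $A,B$ for which all these curves have a factor of genus at most one are the subject of \cite[Conjecture 4.2]{conj}. Most of our work goes into the following theorem.

\begin{theorem}\label{t4}
Let $A$ and $B$ be rational functions of degree at least two, and assume that $A$ is non-special. Then every curve \eqref{curves} has an irreducible factor of genus zero or one if and only if $A$ and $B$ have a common iterate.
\end{theorem}

Theorem \ref{t4} has an arithmetic consequence, in which special functions need not be excluded.

\begin{theorem}\label{t5}
Let $A$ and $B$ be complex rational functions of degree at least two. If a forward orbit of $A$ and a forward orbit of $B$ have infinite intersection, then $A$ and $B$ have a common iterate.
\end{theorem}

For polynomials, this is the theorem of Ghioca, Tucker, and Zieve \cite{gtz}, \cite{gtz2}. For tame functions, it was proved by Pakovich \cite{tame}, who also stated the general case as a conjecture.

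The approach of \cite{gtz2} and \cite{tame} relies on a description of the decompositions of iterates. We use no such description. Instead, we attach to $A$ the function
\begin{equation}\label{rA}
r_A(v)=\lim_{n\to\infty}\Big(1-\frac{|(A^{\circ n})^{-1}(v)|}{(\deg A)^n}\Big),\qquad v\in\PP,
\end{equation}
whose values add up to $2$. This is all the ramification that the Riemann--Hurwitz formula allows for a tower of curves of genus at most one. Hence the condition on the curves \eqref{curves} forces $r_A=r_B$. Moreover, a curve in the tower whose ramification falls short of $r_A$ by $\varepsilon$ at a single point has degree at most $2/\varepsilon$. This produces infinitely many factors of bounded bidegree, and then a common iterate, except in one postcritically finite situation. In that situation we show that iterates of $A$ and $B$ have a common Poincar\'e function.

Several ingredients come from earlier work. Towers of fiber products with the iterates of a single function, and the stabilization of degrees used in Lemma \ref{mid}, appear in \cite{aol} (see also \cite{cjs}). Backward sequences of curves of bounded degree were studied by Xie \cite[Proposition 8.5]{xie}. The use of Poincar\'e functions for commuting maps is classical (see \cite{ritt}, \cite{er}), and the backward orbit chosen in Lemma \ref{fix} is suggested by the laminations of Lyubich and Minsky \cite{lm}.

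Section \ref{s2} collects the known results that we need. In Section \ref{s3}, we introduce ramification functions of infinite extensions, and in Section \ref{s4} we use them to prove Theorem \ref{t4}. Section \ref{s5} contains the proof of Theorem \ref{t5}. Section \ref{s6} treats semigroups of special functions. In Section \ref{s7}, we prove Theorems \ref{t1}--\ref{t3}.

\section{Preliminaries}\label{s2}

\subsection{Amenable semigroups}
Commutative semigroups and solvable groups are amenable, and left or right amenability passes to homomorphic images \cite{day}. We need two more general results, each of which has a mirror version. The first is due to Mitchell \cite{mit}, and the second is \cite[Propositions 1.24 and 1.25]{pat}.

\begin{theorem}\label{mitchell}
Let $S$ be a subsemigroup of a left amenable semigroup $S'$. If for every finite set $F\subseteq S'$ there is $u\in S$ with $Fu\subseteq S$, then $S$ is left amenable. \qed
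\end{theorem}

\begin{theorem}\label{quot}
Let $S$ be a right reversible semigroup, and write $x\sim y$ if $sx=sy$ for some $s\in S$. Then $\sim$ is a congruence, and $S$ is right amenable if and only if $S/{\sim}$ is right amenable. \qed
\end{theorem}

Note that in a left reversible semigroup any finite collection of non-empty right ideals has non-empty intersection.

\subsection{Commuting functions and the measure of maximal entropy}
Set $C_\infty(R)=\bigcup_{k\geq 1}C(R^{\circ k})$. The three parts of the next theorem are taken from \cite{ritt}, \cite[Section 2]{amen}, and \cite[Corollary 1.4]{bea}, respectively.

\begin{theorem}\label{cent}
Let $R$ be a non-special rational function.
\begin{enumerate}[label=\rm(\alph*)]
\item Every function of degree at least two commuting with $R$ has a common iterate with $R$.
\item Every subsemigroup of $C_\infty(R)$ is cancellative and amenable.
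\item $C_\infty(R)=C(R^{\circ s})$ for some $s\geq 1$. \qed
\end{enumerate}
\end{theorem}

Let $A$ be of degree $d\geq 2$. Its \emph{exceptional set} ${\rm Exc}(A)$ is the largest finite set $E$ with $A^{-1}(E)=E$. It has at most two points, and it has two only if $A$ is conjugate to $z^{\pm d}$. We use the following theorem of \cite{flm} and \cite{lyu}.

\begin{theorem}\label{equi}
The measure $\mu_A$ has no atoms and satisfies $A^*\mu_A=d\mu_A$. For $v\notin {\rm Exc}(A)$, the measures $d^{-n}(A^{\circ n})^*\delta_v$ converge weakly to $\mu_A$. The convergence is uniform for $v$ in a compact subset of $\PP\setminus{\rm Exc}(A)$. \qed
\end{theorem}

\subsection{Special functions and orbifolds}
For $A$ of degree at least two and $v\in\PP$, let $\nu_A(v)\in\N\cup\{\infty\}$ be the least common multiple of the local degrees $\deg_uA^{\circ n}$, taken over all $n\geq 1$ and all $u$ with $A^{\circ n}(u)=v$. This function does not change when $A$ is replaced by an iterate. The set $P_A=\{\nu_A>1\}$ is the \emph{postcritical set} of $A$, that is, the union of the forward orbits of the critical values of $A$.

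We call a function $\nu:\PP\to\N\cup\{\infty\}$ \emph{Euclidean} if $\sum_v(1-1/\nu(v))=2$. The values of such a function different from $1$ form one of the collections
\[
(\infty,\infty),\quad (2,2,\infty),\quad (2,2,2,2),\quad (3,3,3),\quad (2,4,4),\quad (2,3,6).
\]
A rational function $F$ is a \emph{self-covering} of $\nu$ if
\[
\nu(F(z))=\nu(z)\deg_zF\qquad\text{for all } z\in\PP.
\]
The next two statements are standard (see \cite[Section 9]{dh} and \cite{lat}).

\begin{theorem}\label{orb}
If $\sum_v(1-1/\nu_A(v))\leq 2$, then $A$ is special. Conversely, if $A$ is special, then $\nu_A$ is Euclidean and $A$ is a self-covering of $\nu_A$. \qed
\end{theorem}

\begin{theorem}\label{lift}
Let $\nu$ be Euclidean. Then there exist a group $G=\C/\Lambda$, where $\Lambda$ is a discrete subgroup of rank one or two, a finite group $\Gamma$ of units of the ring $\mathcal R=\{a\in\C: a\Lambda\subseteq\Lambda\}$, and a holomorphic map $\pi$ of $G$ onto $\{\nu<\infty\}$ whose fibers are the $\Gamma$-orbits, with the following property. Every self-covering $F$ of $\nu$ has a \emph{lift}, that is, a map
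\begin{equation}\label{aff}
\widetilde F(x)=ax+b,\qquad a\in\mathcal R\setminus\{0\},\quad b\in G,
\end{equation}
such that $F\circ\pi=\pi\circ\widetilde F$. The lifts of $F$ are exactly the maps $\gamma\circ\widetilde F$, $\gamma\in\Gamma$, and $|a|>1$ if $\deg F\geq 2$. \qed
\end{theorem}

We call $a$ the \emph{linear part} of \eqref{aff}. For $\gamma\in\Gamma$, the maps $\widetilde F\circ\gamma$ and $\gamma\circ\widetilde F$ are lifts of $F$ with the same linear part, so they coincide. Thus $\Gamma$ commutes with all lifts.

\section{Ramification functions}\label{s3}

By a \emph{function field} we mean the field $L$ of meromorphic functions on a compact Riemann surface $X_L$, and we denote the genus of $X_L$ by $g(L)$. For a finite extension $L'/L$ with the corresponding map $f:X_{L'}\to X_L$, we set
\[
r_{L'/L}(v)=1-\frac{|f^{-1}(v)|}{[L':L]},\qquad v\in X_L.
\]
This number vanishes if $L'/L$ is unramified over $v$, and is at least $1/[L':L]$ otherwise. It does not decrease when $L'$ is enlarged. The Riemann--Hurwitz formula reads
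\begin{equation}\label{rh}
\sum_{v\in X_L}r_{L'/L}(v)=2-2g(L)-\frac{2-2g(L')}{[L':L]}.
\end{equation}
For an arbitrary algebraic extension $M/L$, we define $r_{M/L}(v)\in[0,1]$ as the supremum of $r_{L'/L}(v)$ over the finite subextensions $L'/L$.

\begin{lemma}\label{tower}
Let $L\subseteq L'\subseteq M$, where $L'/L$ is finite, and let $f:X_{L'}\to X_L$ be the corresponding map. Then
\begin{equation}\label{tow}
1-r_{M/L}(v)=\frac1{[L':L]}\sum_{x\in f^{-1}(v)}\big(1-r_{M/L'}(x)\big).
\end{equation}
In particular, for every $x\in X_{L'}$ the following statements hold.
\begin{enumerate}[label=\rm(\alph*)]
\item $r_{M/L}(f(x))\geq r_{M/L'}(x)/[L':L]$.
\item If $0<r_{M/L'}(x)<1$, then $0<r_{M/L}(f(x))<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $M/L$ is finite, both sides of \eqref{tow} equal the number of points of $X_M$ over $v$ divided by $[M:L]$. The general case follows by passing to the limit. The sum in \eqref{tow} has at most $[L':L]$ terms, all of them in $[0,1]$. This gives (a) and (b).
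\end{proof}

\begin{lemma}\label{sum}
Let $M/L$ be an infinite algebraic extension all of whose finite subextensions have genus at most one. Then $\sum_v r_{M/L}(v)=2-2g(L)$.
\end{lemma}

\begin{proof}
The last term in \eqref{rh} tends to zero as $L'$ grows, and the monotone convergence theorem applies.
\end{proof}

Let $A$ be a rational function of degree $d\geq2$, and let $z_0,z_1,\dots$ be elements of an algebraic closure of $\C(t)$ such that $z_0=t$ and $A(z_{n+1})=z_n$. We identify the Riemann surface of $\C(z_n)$ with $\PP$ by means of $z_n$. Then for every $n$ the function \eqref{rA} coincides with $r_{K/\C(z_n)}$, where $K=\bigcup_j\C(z_j)$. It does not change when $A$ is replaced by an iterate, and it is positive exactly on $P_A$. By the above lemmas,
\begin{equation}\label{prop}
\sum_v r_A(v)=2,\qquad r_A(A(v))\geq \frac{r_A(v)}{d}.
\end{equation}
Furthermore, $r_A(v)\geq d^{-n}$ if $v$ is a critical value of $A^{\circ n}$.

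\begin{lemma}\label{rspec}
If $A$ is special, then $r_A=1-1/\nu_A$.
\end{lemma}

\begin{proof}
Since $\deg_uA^{\circ n}\leq\nu_A(v)$ for every preimage $u$ of $v$, we have $r_A\leq 1-1/\nu_A$. Both functions have sum $2$, by \eqref{prop} and Theorem \ref{orb}.
\end{proof}

\section{The curves $A^{\circ n}(x)-B^{\circ n}(y)=0$}\label{s4}

Throughout this section, $A$ and $B$ are rational functions of degrees $d_A,d_B\geq 2$ such that every curve \eqref{curves} has a factor of genus at most one.

\subsection{The joint tower}
Fix $z_n$, $n\geq0$, as in Section \ref{s3}. Let $W_n$ be the set of elements $w$ of the algebraic closure of $\C(t)$ such that $B^{\circ n}(w)=t$ and $\C(z_n,w)$ has genus at most one. The sets $W_n$ are finite, and they are non-empty by assumption. Since the genus does not increase on passing to a subfield, $B$ maps $W_{n+1}$ into $W_n$. By K\"onig's lemma, we can choose $w_n\in W_n$ with $w_0=t$ and $B(w_{n+1})=w_n$. Set
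\[
L_{n,m}=\C(z_n,w_m),\qquad M=\bigcup_{n\geq 0}L_{n,n}.
\]
Below, the letter $L$ always denotes a finite extension of $\C(t)$ contained in $M$. Every such $L$ has genus at most one.

\begin{lemma}\label{key}
The functions $r_A$, $r_B$, $r_{M/\C(z_n)}$, $r_{M/\C(w_n)}$, $n\geq 0$, are all equal to one function $r$. Moreover, for every $L$ and every $v\in\PP$,
\begin{equation}\label{defect}
[L:\C(t)]\cdot\big(r(v)-r_{L/\C(t)}(v)\big)\leq 2.
\end{equation}
\end{lemma}

\begin{proof}
Since $M$ contains all $z_j$, we have $r_{M/\C(z_n)}\geq r_A$. Both functions have sum $2$ by Lemma \ref{sum}, so they are equal. In the same way, $r_{M/\C(w_n)}=r_B$. For $n=0$ we obtain $r_A=r_B$. Finally, the function $r-r_{L/\C(t)}$ is non-negative, and by \eqref{rh} its sum is $(2-2g(L))/[L:\C(t)]$.
\end{proof}

In particular, $A$ and $B$ have the same postcritical set $P=\{r>0\}$. \emph{For the rest of the section we assume that $A$ is non-special.} Apart from the final appeal to Ritt's theorem, this is used only through the next lemma, whose conclusion is symmetric in $A$ and $B$.

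\begin{lemma}\label{mid}
For every $L$ there is $x\in X_L$ with $0<r_{M/L}(x)<1$. Consequently, $g(L)=0$, and $r_{M/L}$ is positive at three or more points.
\end{lemma}

\begin{proof}
Suppose that $r_{M/L}$ takes only the values $0$ and $1$. Choose $n$ for which the non-increasing sequence $[L(z_n):\C(z_n)]$ attains its minimum. Set $L'=L(z_n)$, and let $f:X_{L'}\to\PP$ be the map given by $z_n$. By Lemma \ref{tower}(b), the function $r_{M/L'}$ also takes only the values $0$ and $1$.

By the choice of $n$, for every $j\geq 1$ we have $[L'(z_{n+j}):\C(z_{n+j})]=\deg f$. This means that the fiber product of $f$ and $A^{\circ j}$ is irreducible, with function field $L'(z_{n+j})$. Thus, whenever $f(x)=A^{\circ j}(u)$, the Riemann surface of $L'(z_{n+j})$ has a point $x'$ lying over both $x$ and $u$. If $r_{M/L'}(x)=0$, then $x'$ is unramified over $x$, and so $\deg_uA^{\circ j}$ divides $\deg_xf$. As $j$ and $u$ are arbitrary, $\nu_A(f(x))$ is then finite and divides $\deg_x f$. Now \eqref{tow} gives
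\[
1-r(v)=\frac{|\{x\in f^{-1}(v): r_{M/L'}(x)=0\}|}{\deg f}\leq\frac1{\nu_A(v)}.
\]
Hence $\sum_v(1-1/\nu_A(v))\leq\sum_v r(v)=2$, and $A$ is special by Theorem \ref{orb}. This contradiction proves the first assertion.

By Lemma \ref{sum}, it follows that $g(L)=0$ and that the sum of $r_{M/L}$ equals $2$. Its values do not exceed $1$, and one of them lies strictly between $0$ and $1$. So at least three of them are positive.
\end{proof}

\subsection{Factors of bounded bidegree}

\begin{proposition}\label{bounded}
Assume that there are a constant $D$ and a sequence of pairs $(n,m)$, with $n\to\infty$ and $m\to\infty$, for which
\[
[L_{n,m}:\C(z_n)]\leq D,\qquad [L_{n,m}:\C(w_m)]\leq D.
\]
Then $A$ and $B$ have a common iterate.
\end{proposition}

\begin{proof}
Let $L=L_{n,m}$ be one of these fields. By Lemma \ref{mid}, $X_L$ is a sphere. The functions $z_n$ and $w_m$ define maps $f,g:X_L\to\PP$ of degree at most $D$ such that
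\begin{equation}\label{fg}
A^{\circ n}\circ f=B^{\circ m}\circ g.
\end{equation}
If $v$ is a critical value of $f$, then $r(v)\geq r_{L/\C(z_n)}(v)\geq 1/D$, and likewise for $g$. So the critical values of $f$ and $g$ lie in the finite set $T_0=\{r\geq 1/D\}$. By the Riemann existence theorem, there is a finite collection $\mathcal F$ of rational functions, independent of $(n,m)$, such that each of $f$, $g$ has the form $h\circ\alpha$ with $h\in\mathcal F$ and $\alpha:X_L\to\PP$ an isomorphism.

We claim that there is a finite set $T$, independent of $(n,m)$, such that $f^{-1}(T)\cap g^{-1}(T)$ has at least three points. If $P$ is finite, take $T=P$. Indeed, by Lemma \ref{tower}(a), both $f$ and $g$ send into $P$ every point where $r_{M/L}$ is positive, and there are at least three such points.

If $P$ is infinite, fix distinct points $v_1,v_2,v_3\in P\setminus T_0$. As $v_i$ is not a critical value of $f$, formula \eqref{tow} says that $r(v_i)$ is the average of $r_{M/L}$ over $f^{-1}(v_i)$. So there is $x_i\in f^{-1}(v_i)$ with $r_{M/L}(x_i)\geq r(v_i)$, and then $r(g(x_i))\geq r(v_i)/D$ by Lemma \ref{tower}(a). Hence the set $T=\{r\geq \min_i r(v_i)/D\}$ has the required property.

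Choose a coordinate on $X_L$ in which three points of $f^{-1}(T)\cap g^{-1}(T)$ become $0,1,\infty$. Then each of $f$, $g$ equals $h\circ\alpha$, where $h\in \mathcal F$ and $\alpha$ is a M\"obius transformation sending $0,1,\infty$ into the finite set $h^{-1}(T)$. This leaves finitely many possibilities for the pair of rational functions $(f,g)$. So the same pair satisfies \eqref{fg} for $(n,m)$ and for $(n+i,m+j)$ with some $i,j\geq 1$. For $F=A^{\circ n}\circ f=B^{\circ m}\circ g$ we obtain $A^{\circ i}\circ F=B^{\circ j}\circ F$, whence $A^{\circ i}=B^{\circ j}$.
\end{proof}

\subsection{Infinite postcritical set}

\begin{proposition}\label{inf}
If $P$ is infinite, then $A$ and $B$ have a common iterate.
\end{proposition}

\begin{proof}
Some critical value $v_0$ of $A$ has an infinite orbit $v_j=A^{\circ j}(v_0)$. By \eqref{prop}, we have $r(v_j)\to0$ and $r(v_{j+1})\geq r(v_j)/d_A$. Let $n$ be so large that $d_A^{-n}\leq r(v_0)$, and let $v$ be the first point of the orbit with $r(v)<d_A^{-n}$. Then $r(v)\geq d_A^{-n-1}$.

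Define $m$ by $d_B^m\leq d_A^n<d_B^{m+1}$. Since $r(v)<d_A^{-n}\leq d_B^{-m}$, the point $v$ is a critical value neither of $A^{\circ n}$ nor of $B^{\circ m}$. Therefore the compositum $L_{n,m}$ is unramified over $t=v$, and \eqref{defect} yields
\[
[L_{n,m}:\C(t)]\leq 2/r(v)\leq 2d_A^{n+1}.
\]
Thus Proposition \ref{bounded} applies with $D=2d_Ad_B$.
\end{proof}

\subsection{Finite postcritical set}
Assume now that $P$ is finite. For any $N\geq 1$, we are free to replace $A,B,z_n,w_n$ by $A^{\circ N},B^{\circ N},z_{Nn},w_{Nn}$, since this changes neither $M$ nor $r$.

\begin{lemma}\label{fix}
After such a replacement, there exist a common fixed point $p$ of $A$ and $B$ with $0<r(p)<1$, and points $y_n\in X_{L_{n,n}}$, $n\geq 0$, such that $z_n(y_n)=w_n(y_n)=p$.
\end{lemma}

\begin{proof}
Let $Z_n$ be the set of points of $X_{L_{n,n}}$ at which $0<r_{M/L_{n,n}}<1$. It is non-empty by Lemma \ref{mid}. By Lemma \ref{tower}(b), the functions $z_n$ and $w_n$ map $Z_n$ into $P$, so $Z_n$ is finite. By the same lemma, the natural projection maps $Z_{n+1}$ into $Z_n$. Hence there is a compatible sequence $y_n\in Z_n$. Set $p=t(y_0)$, so that $0<r(p)<1$.

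The points $z_n(y_n)$ form an infinite backward orbit of $p$ under $A$ inside the finite set $P$. Hence all of them are periodic for $A$. Likewise, the points $w_n(y_n)$ form a backward orbit of $p$ under $B$ consisting of periodic points of $B$. It remains to take for $N$ a common multiple of the periods of all the cycles of $A$ and of $B$ contained in $P$.
\end{proof}

Set $k_A=\deg_pA$ and $k_B=\deg_pB$. If $k_A=d_A$, then $p$ is its own only preimage under $A$, so that $r(p)=1$. The same holds for $B$. Therefore
\begin{equation}\label{kd}
k_A<d_A,\qquad k_B<d_B.
\end{equation}
We first treat the case where $p$ is critical for one of the functions.

\begin{lemma}\label{est}
Assume that all the ramification indices of $L/\C(t)$ over $p$ divide $N$, and that $k_A^j$ does not divide $N$. Then
\[
[L:\C(t)]\leq 4N(d_A/k_A)^j.
\]
The same is true with $B$ in place of $A$.
\end{lemma}

\begin{proof}
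Set $L'=L(z_j)$. For a point $x\in X_{L'}$ with $t(x)=p$, let $e(x)$ be its ramification index over $\C(t)$, and let $e_0(x)$ be the ramification index over $\C(t)$ of its image in $X_L$. The ratios $e(x)/e_0(x)$ are positive integers, which add up to $[L':L]$ over each point of $X_L$. Hence
\[
r_{L'/\C(t)}(p)-r_{L/\C(t)}(p)=\frac1{[L':\C(t)]}\sum_{t(x)=p}\Big(\frac{e(x)}{e_0(x)}-1\Big).
\]
If $z_j(x)=p$, then $k_A^j$ divides $e(x)$ but not $e_0(x)$. For such $x$ we have $e(x)\geq 2e_0(x)$, so the corresponding term is at least $e(x)/(2N)$. Furthermore,
\[
\sum_{z_j(x)=p}e(x)=k_A^j\,[L':\C(z_j)]=(k_A/d_A)^j\,[L':\C(t)].
\]
Thus $r(p)-r_{L/\C(t)}(p)\geq (k_A/d_A)^j/(2N)$, and the lemma follows from \eqref{defect}.
\end{proof}

\begin{proposition}\label{super}
If $k_A>1$ or $k_B>1$, then $A$ and $B$ have a common iterate.
\end{proposition}

\begin{proof}
By symmetry, we may assume that $k_A>1$. Let $c$ be the product of the local degrees of $A$ at all its critical points and of the local degrees of $B$ at all its critical points. An orbit that arrives at the fixed point $p$ visits every other point at most once. Therefore the local degrees of $A^{\circ n}$ over $p$ divide $ck_A^n$, and those of $B^{\circ m}$ divide $ck_B^m$.

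Denoting by $v_q$ the $q$-adic valuation, set
\[
\theta=\min_{q\mid k_A}\frac{v_q(k_B)}{v_q(k_A)},
\]
where $q$ runs over the prime divisors of $k_A$. Then $k_A^\theta\leq k_B$. If the minimum is attained at $q$, and $j=\lfloor\theta m\rfloor+v_q(c)+1$, then $k_A^j$ does not divide $ck_B^m$. So Lemma \ref{est} with $L=\C(w_m)$ gives $d_B^m\leq 4ck_B^m(d_A/k_A)^j$. Taking $m$th roots and letting $m\to\infty$, we find that
\[
d_B/k_B\leq(d_A/k_A)^\theta.
\]
By \eqref{kd}, this implies that $\theta>0$, and hence that $k_B>1$. We may therefore exchange the roles of $A$ and $B$, obtaining a number $\theta'>0$ such that
\[
k_B^{\theta'}\leq k_A,\qquad d_A/k_A\leq(d_B/k_B)^{\theta'}.
\]
The two inequalities between $k_A$ and $k_B$ give $\theta\theta'\leq1$, while the other two give $\theta\theta'\geq1$. So all four are equalities. It follows that $k_B=k_A^\theta$ and $d_B=d_A^\theta$.

Since $\theta$ is rational, there are infinitely many pairs $(n,m)$ with $n=\theta m$. For these pairs, $k_A^n=k_B^m$ and $d_A^n=d_B^m$. By Abhyankar's lemma, a ramification index in a compositum is the least common multiple of the corresponding indices in the two fields. Hence the ramification indices of $L_{n,m}/\C(t)$ over $p$ divide $N=ck_A^n$. Fix $j_0$ such that $k_A^{j_0}$ does not divide $c$. Lemma \ref{est} with $j=n+j_0$ gives
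\[
[L_{n,m}:\C(t)]\leq 4c\,(d_A/k_A)^{j_0}\,d_A^n,
\]
and Proposition \ref{bounded} applies.
\end{proof}

\begin{proposition}\label{rep}
If $k_A=k_B=1$, then $A$ and $B$ commute.
\end{proposition}

\begin{proof}
We may assume that $p=0$. A cycle of a postcritically finite map is superattracting or repelling \cite[Corollary 14.5]{mil}, so the multipliers $\lambda_A=A'(0)$ and $\lambda_B=B'(0)$ have modulus greater than one. Let $\Phi$ and $\Psi$ be the corresponding Poincar\'e functions. They are meromorphic on $\C$, vanish at $0$, have derivative $1$ there, and satisfy
\[
\Phi(\lambda_Au)=A(\Phi(u)),\qquad \Psi(\lambda_Bu)=B(\Psi(u)).
\]
Let $\beta_m$ be the local inverse of $B^{\circ m}$ fixing $0$, and let $h_m$ be the germ of $\beta_m\circ\Phi$ at $0$.

Let us show first that $h_m$ extends to a meromorphic function on $\C$. Take a disc $U$ centered at $0$ with $U\cap P=\{0\}$. Given $\rho>0$, choose $n\geq m$ such that $\Phi(\lambda_A^{-n}u)\in U$ for $|u|<\rho$. By Lemma \ref{key}, the critical values of $z_n:X_{L_{n,n}}\to\PP$ lie in $P$. Since $A^{\circ n}$ and $B^{\circ n}$ are unramified at $0$, Abhyankar's lemma shows that $z_n$ is unramified at $y_n$. The component of $z_n^{-1}(U)$ containing $y_n$ is a connected covering of $U$ branched at most over $0$. So it has only one point over $0$, and it is mapped onto $U$ isomorphically. Let $\sigma$ be the inverse isomorphism. The function
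\[
h(u)=w_m\big(\sigma(\Phi(\lambda_A^{-n}u))\big)
\]
is meromorphic for $|u|<\rho$. We have $h(0)=w_m(y_n)=0$, and the identity $B^{\circ m}(w_m)=A^{\circ n}(z_n)$ gives $B^{\circ m}\circ h=\Phi$. Hence $h$ extends $h_m$. As $\rho$ is arbitrary, $h_m$ is meromorphic on $\C$, and $B^{\circ m}\circ h_m=\Phi$ everywhere.

Next, we show that $h_m\to0$ locally uniformly on $\C$. Given $u_0\in\C$, choose a cycle of $B$ of length at least three that does not contain $\Phi(u_0)$. On some neighborhood of $u_0$ the function $\Phi$ omits this cycle, and therefore so does every $h_m$. By Montel's theorem, the family $\{h_m\}$ is normal. Since $0$ is a repelling fixed point of $B$, we have $h_m\to 0$ near the origin. So every limit function of the family vanishes identically.

Now let $\Phi^{-1}$ and $\Psi^{-1}$ denote the local inverses at $0$, and consider the germ $H=\Psi^{-1}\circ\Phi$. For every $m$ we have $H=\lambda_B^m\,\Psi^{-1}\circ h_m$ near $0$, and the right-hand side is holomorphic on any given disc once $m$ is large. Thus $H$ extends to an entire function. By symmetry, so does the inverse germ $\Phi^{-1}\circ\Psi$. Hence $H$ is an automorphism of $\C$ with $H(0)=0$ and $H'(0)=1$, that is, the identity. So $\Phi=\Psi$, and
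\[
(A\circ B)(\Phi(u))=\Phi(\lambda_A\lambda_Bu)=(B\circ A)(\Phi(u)). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
If $A^{\circ k}=B^{\circ l}$, then the functions $x=A^{\circ(kn-n)}(s)$ and $y=B^{\circ(ln-n)}(s)$ parametrize a factor of \eqref{curves}, which therefore has genus zero. The converse follows from Propositions \ref{inf}, \ref{super}, and \ref{rep}, combined in the last case with Theorem \ref{cent}(a).
\end{proof}

\section{Intersections of orbits}\label{s5}

\begin{proof}[Proof of Theorem \ref{t5}]
Assume that the $A$-orbit of $\xi$ and the $B$-orbit of $\eta$ have infinite intersection. We begin with the reduction used in \cite{tame}. Let $K$ be a finitely generated field over which $A,B,\xi,\eta$ are defined. For each $n$, all but finitely many common points of the orbits have the form $A^{\circ n}(x)=B^{\circ n}(y)$ with $x,y\in K$. So some irreducible factor of \eqref{curves} has infinitely many $K$-points. By the theorem of Faltings \cite{fal}, its genus is at most one. If $A$ or $B$ is non-special, it remains to apply Theorem \ref{t4}.

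Suppose that both functions are special. Lemma \ref{key} was proved without any assumption of non-speciality, so $r_A=r_B$. By Lemma \ref{rspec}, we have $\nu_A=\nu_B$. In the notation of Theorem \ref{lift}, the functions $A$ and $B$ thus have lifts $\widetilde A$ and $\widetilde B$ to the same group $G$. Their linear parts $a$ and $b$ have modulus greater than one.

The set $\{\nu_A=\infty\}$ is finite and invariant under $A$ and $B$, so $\xi=\pi(x)$ and $\eta=\pi(y)$ for some $x,y\in G$. Since $\Gamma$ is finite and commutes with $\widetilde B$, after replacing $y$ by a suitable $\gamma y$ we have
\begin{equation}\label{meet}
\widetilde A^{\circ n_i}(x)=\widetilde B^{\circ m_i}(y)
\end{equation}
for some strictly increasing sequences $n_i$ and $m_i$. Multiplication by a non-zero element of $\mathcal R$ is surjective on $G$, so $\widetilde A$ and $\widetilde B$ have fixed points $x_0$ and $y_0$. Then \eqref{meet} becomes
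\[
a^{n_i}(x-x_0)-b^{m_i}(y-y_0)=y_0-x_0.
\]
Non-zero elements of $\mathcal R$ have finite kernels on $G$, and the orbit of $x$ is infinite. Hence $x-x_0$ is not a torsion element of the $\mathcal R$-module $G$. So there is an $\mathcal R$-linear map $\ell$ from $G$ to the field of fractions of $\mathcal R$ with $\ell(x-x_0)=1$. Applying it, we obtain
\[
a^{n_i}-c_1b^{m_i}=c_2
\]
for all $i$, where $c_1,c_2\in\C$ are constants. The numbers $a^{n_i}$ are distinct, so $c_1\neq0$. The equation $X+Y=1$ has only finitely many solutions in a finitely generated subgroup of $\C^*$ \cite{lang}, so $c_2=0$.

It follows that $a^k=b^l$ for $k=n_2-n_1$ and $l=m_2-m_1$. The affine maps $\widetilde A^{\circ k}$ and $\widetilde B^{\circ l}$ have the same linear part, and by \eqref{meet} they agree at the point $\widetilde A^{\circ n_1}(x)$. So they coincide, and $A^{\circ k}=B^{\circ l}$.
\end{proof}

\section{Semigroups of special functions}\label{s6}

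\subsection{A common orbifold}

\begin{lemma}\label{common}
Let $S$ be a semigroup of rational functions such that $\overline S$ is non-empty and consists of special functions. Then all elements of $S$ are self-coverings of one Euclidean function $\nu$.
\end{lemma}

\begin{proof}
Fix $A\in\overline S$ and set $\nu=\nu_A$. Let $v\in P_A$, and let $k$ be large. If $\nu(v)$ is finite, then $v$ has at least $(\deg A)^k/\nu(v)$ preimages under $A^{\circ k}$. One of them lies outside $P_A$, and the local degree of $A^{\circ k}$ at this preimage is $\nu(v)$. If $\nu(v)=\infty$, then $v$ has at most two preimages, and the local degree at one of them exceeds $6$.

For any $Q\in S$, the function $F=A^{\circ k}\circ Q$ is special, so $\nu_F$ is Euclidean. In particular, its finite values do not exceed $6$. By the previous paragraph, $\nu_F\geq\nu$ everywhere. As both functions are Euclidean, $\nu_F=\nu$. Thus $F$ and $A^{\circ k}$ are self-coverings of $\nu$, and
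\[
\nu(Q(z))\deg_{Q(z)}A^{\circ k}=\nu(F(z))=\nu(z)\deg_zQ\,\deg_{Q(z)}A^{\circ k}.
\]
Cancelling the last factor, we see that $Q$ is a self-covering of $\nu$.
\end{proof}

\subsection{Semigroups of affine maps}
The construction of an invariant mean in the next proof adapts Klawe's treatment of semidirect products with surjective endomorphisms \cite{kla}.

\begin{proposition}\label{affine}
Let $\Sigma$ be a semigroup of maps of $G$ of the form \eqref{aff}. If $\Sigma$ is left (right) reversible, then it is left (right) amenable.
\end{proposition}

\begin{proof}
The linear parts of the elements of $\Sigma$ form a commutative semigroup $\mathcal A\subset\C^*$. We write composition as a product. For $\tau\in G$, the map $x\mapsto s(x)+\tau$ is denoted by $s+\tau$. If $a$ is the linear part of $s$, then
\[
(s+\tau)u=su+\tau,\qquad s(u+\tau)=su+a\tau.
\]

Suppose that $\Sigma$ is left reversible. For $\tau\in G$, the set $I_\tau=\{s\in\Sigma: s+\tau\in\Sigma\}$ is a right ideal of $\Sigma$. Let $N$ be the set of $\tau$ for which $I_\tau\neq\emptyset$. Two elements of $\Sigma$ with the same linear part differ by an element of $N$. If $\tau,\tau'\in N$, then there is $s\in I_\tau\cap I_{\tau'}$, and so $\tau-\tau'\in N$. Thus $N$ is a subgroup of $G$.

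We claim that $aN=N$ for every $a\in\mathcal A$. Let $s\in\Sigma$ have linear part $a$, and let $\tau\in N$. If $u\in I_\tau$, then $su\in I_{a\tau}$, so $a\tau\in N$. On the other hand, $(I_\tau\cap s\Sigma)+\tau$ is a non-empty right ideal of $\Sigma$, so it meets $s\Sigma$. This means that $su+\tau=su'$ for some $u,u'\in\Sigma$. Then $u$ and $u'$ have the same linear part, so $u'=u+\tau'$ with $\tau'\in N$, and $\tau=a\tau'$. This proves the claim.

It follows that $\Sigma'=\{s+\tau: s\in\Sigma,\ \tau\in N\}$ is a semigroup. Its elements with a given linear part $a$ form a single coset $s_a+N$. The translation invariant means on $N$ form a non-empty convex set, compact in the weak* topology. The surjective endomorphisms $a\in\mathcal A$ of $N$ act on this set by commuting continuous affine maps. By the Markov--Kakutani theorem, there is a translation invariant mean $m_N$ on $N$ fixed by all of them. For $\varphi\in\ell_\infty(\Sigma')$, set
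\[
m_a(\varphi)=m_N\big(\tau\mapsto\varphi(s_a+\tau)\big).
\]
This does not depend on the choice of $s_a$. If $s\in\Sigma'$ has linear part $b$, then
\[
m_a\big(x\mapsto\varphi(sx)\big)=m_N\big(\tau\mapsto\varphi(ss_a+b\tau)\big)=m_{ba}(\varphi).
\]
Applying an invariant mean on $\mathcal A$ to the function $a\mapsto m_a(\varphi)$, we therefore obtain a left invariant mean on $\Sigma'$.

Finally, for $s\in\Sigma$ and $\tau\in N$, the elements $u\in\Sigma$ with $(s+\tau)u\in\Sigma$ form a right ideal. It is non-empty because $s\Sigma$ meets $I_\tau$. Intersecting finitely many such ideals, we see that the pair $\Sigma\subseteq\Sigma'$ satisfies the assumption of Theorem \ref{mitchell}. So $\Sigma$ is left amenable.

Suppose now that $\Sigma$ is right reversible. Let $T$ be the subgroup of $G$ formed by the elements annihilated by some $a\in\mathcal A$. Every $a\in\mathcal A$ induces an automorphism of $G/T$. So the group $\langle\mathcal A\rangle\subseteq\C^*$ acts on $G/T$, and we have a homomorphism
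\[
\Sigma\to(G/T)\rtimes\langle\mathcal A\rangle,\qquad (x\mapsto ax+b)\mapsto(b \bmod T,\ a).
\]
Two elements $u,u'$ have the same image exactly when $su=su'$ for some $s\in\Sigma$. Thus the image $\Sigma_0$ is the quotient $\Sigma/{\sim}$ of Theorem \ref{quot}. It is a right reversible subsemigroup of a solvable group. Hence $\Sigma_0^{-1}\Sigma_0$ is a solvable group, and every finite subset $F$ of it satisfies $uF\subseteq\Sigma_0$ for some $u\in\Sigma_0$. By the mirror version of Theorem \ref{mitchell}, the semigroup $\Sigma_0$ is right amenable. By Theorem \ref{quot}, so is $\Sigma$.
\end{proof}

\begin{theorem}\label{spec}
Let $S$ be a semigroup of rational functions such that $\overline S$ is non-empty and consists of special functions. If $S$ is left (right) reversible, then it is left (right) amenable.
\end{theorem}

\begin{proof}
By Lemma \ref{common} and Theorem \ref{lift}, the lifts of all the elements of $S$ form a semigroup $\Sigma$ of affine maps of a group $G$, and $S$ is a homomorphic image of $\Sigma$. An equality $A\circ X=B\circ Y$ in $S$ implies, for any choice of lifts, that
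\[
\widetilde A\circ\widetilde X=\gamma\circ\widetilde B\circ\widetilde Y=\widetilde B\circ(\gamma\circ\widetilde Y)
\]
for some $\gamma\in\Gamma$. So $\Sigma$ is left reversible if $S$ is, and the same argument works on the right. It remains to apply Proposition \ref{affine}.
\end{proof}

\begin{remark}
For semigroups of special functions, left amenability does not imply right amenability. Hence Theorem \ref{t2} does not extend to them. Indeed, let $S$ consist of the functions $e^bz^{2^n}$, where $n\geq1$ and $b$ is real with $|b|\leq 2^n-1$. It is isomorphic to the semigroup of maps $s(x)=2^nx+b$, $n\geq 1$, such that $s^{-1}(J)\subseteq J$, where $J=[-1,1]$. For $s_1,s_2$ in this semigroup, the map $x\mapsto s_2^{-1}(s_1(2^nx))$ also belongs to it when $n$ is large. So $S$ is left reversible, and therefore left amenable. However, the preimages of $J$ under $4x+3$ and $4x-3$ are disjoint, so $S$ is not right reversible.
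\end{remark}

\section{Amenable semigroups of rational functions}\label{s7}

\subsection{Left amenable semigroups}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $A\in S$ be non-special. If $S$ is left reversible and $B\in\overline S$, then for every $n$ there are $X,Y\in S$ with $A^{\circ n}\circ X=B^{\circ n}\circ Y$. So every curve \eqref{curves} has a factor of genus zero, and $B$ shares an iterate with $A$ by Theorem \ref{t4}. As this holds for all $B\in \overline S$, we obtain $1\Rightarrow5$.

Assume 5). Then $\overline S\subseteq C_\infty(A)$. If $\sigma\in S$ has degree one, then $\sigma\circ A\in\overline S$ commutes with some $A^{\circ k}$. Cancelling $A$ on the right, we see that $\sigma$ commutes with $A^{\circ k}$. Thus $S\subseteq C_\infty(A)$. By Theorem \ref{cent}(c), we have $C_\infty(A)=C(A^{\circ s})$ for some $s$, and $A^{\circ s}$ is non-special by Theorem \ref{orb}. This proves $5\Rightarrow4$.

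The implication $4\Rightarrow3$ is contained in Theorem \ref{cent}(b), and $3\Rightarrow2\Rightarrow1$ hold for all semigroups. Theorem \ref{cent}(b) also gives $4\Rightarrow6$, since a free semigroup of rank two is not amenable. Finally, $6\Rightarrow1$ holds for all semigroups: in a left cancellative semigroup, elements $a,b$ with $aS\cap bS=\emptyset$ generate a free subsemigroup of rank two (see \cite[Section 2]{amen}).
\end{proof}

\subsection{Right amenable semigroups}
As in \cite{cm1}, we use pullbacks of measures. The uniformity in Theorem \ref{equi} is what allows us to work with reversibility alone.

\begin{lemma}\label{same}
Let $A$ and $B$ be rational functions of degree at least two without exceptional points. If for every $n$ there are rational functions $X_n,Y_n$ with $X_n\circ A^{\circ n}=Y_n\circ B^{\circ n}$, then $\mu_A=\mu_B$.
\end{lemma}

\begin{proof}
Set $F_n=X_n\circ A^{\circ n}$. The measure $F_n^*\delta_0/\deg F_n$ is a convex combination of measures of the form $(A^{\circ n})^*\delta_v/(\deg A)^n$. By Theorem \ref{equi}, these converge to $\mu_A$ uniformly in $v\in\PP$. Hence $F_n^*\delta_0/\deg F_n$ tends to $\mu_A$. By symmetry, it also tends to $\mu_B$.
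\end{proof}

\begin{lemma}\label{exc}
For every rational function $A$ of degree at least two, there is $k\geq1$ such that ${\rm Exc}(A^{\circ k}\circ Q)\subseteq{\rm Exc}(A)$ for all rational functions $Q$.
\end{lemma}

\begin{proof}
The number of preimages of $v$ under $A^{\circ k}$ does not decrease with $k$. For $k=2$, it is at least four for all but finitely many $v$. For each $v\notin{\rm Exc}(A)$, it tends to infinity by Theorem \ref{equi}. So for some $k$ every non-exceptional point has at least three preimages under $A^{\circ k}$, and hence under $A^{\circ k}\circ Q$. Such a point is not exceptional for $A^{\circ k}\circ Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Conditions 2), 3), and 4) are equivalent by \cite[Theorem 1]{cm2}, and $2\Rightarrow1$ holds for all semigroups. Assume that $S$ is right reversible.

Suppose first that some $B\in\overline S$ has no exceptional points, and let $Q\in S$. By Lemma \ref{exc}, the function $B^{\circ k}\circ Q$ has no exceptional points for a suitable $k$. By right reversibility and Lemma \ref{same}, its measure of maximal entropy is $\mu_B$. Therefore
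\[
(\deg B)^k\,Q^*\mu_B=(B^{\circ k}\circ Q)^*\mu_B=(\deg B)^k(\deg Q)\,\mu_B,
\]
that is, $Q^*\mu_B=(\deg Q)\mu_B$. If $\deg Q=1$, this says that $Q$ preserves $\mu_B$. If $\deg Q\geq2$, then $\mu_Q=\mu_B$ by Theorem \ref{equi}, since $\mu_B$ has no atoms. In particular, $\mu_R=\mu_B$, and $S\subseteq E(R)$.

Suppose now that every element of $\overline S$ has an exceptional point. Being non-special, $R$ has exactly one, and after a conjugation we may assume that it is $\infty$. Let $k$ be given by Lemma \ref{exc} for $R$. For every $Q\in S$, the set ${\rm Exc}(R^{\circ k}\circ Q)$ is non-empty, so it equals $\{\infty\}$. Hence $Q^{-1}(\infty)=\{\infty\}$. Thus $S$ is a right reversible semigroup of polynomials containing a non-special polynomial. Such a semigroup is right amenable by \cite[Theorem 1.2]{amen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Amenability on either side implies reversibility on that side. The converse follows from Theorems \ref{t2} and \ref{t3} if $S$ contains a non-special function, and from Theorem \ref{spec} otherwise.
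\end{proof}

\begin{thebibliography}{99}

\bibitem{bea} A. Beaumont, \emph{On the centralizers of endomorphisms of the projective line}, arXiv:2512.13523.

\bibitem{bhpt} J. P. Bell, K. Huang, W. Peng, T. J. Tucker, \emph{A Tits alternative for endomorphisms of the projective line}, J. Eur. Math. Soc. 26 (2024), 4903--4922.

\bibitem{cm1} C. Cabrera, P. Makienko, \emph{Amenability and measure of maximal entropy for semigroups of rational maps}, Groups Geom. Dyn. 15 (2021); arXiv:1912.03377.

\bibitem{cm2} C. Cabrera, P. Makienko, \emph{On amenability and measure of maximal entropy for semigroups of rational maps: II}, Internat. J. Algebra Comput. 33 (2023); arXiv:2109.11601.

\bibitem{cjs} J. Cahn, R. Jones, J. Spear, \emph{Powers in orbits of rational functions: cases of an arithmetic dynamical Mordell--Lang conjecture}, Canad. J. Math. 71 (2019), 773--817.

\bibitem{day} M. M. Day, \emph{Amenable semigroups}, Illinois J. Math. 1 (1957), 509--544.

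\bibitem{dh} A. Douady, J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993), 263--297.

\bibitem{er} A. Eremenko, \emph{Some functional equations connected with the iteration of rational functions}, Leningrad Math. J. 1 (1990), 905--919.

\bibitem{fal} G. Faltings, \emph{Complements to Mordell}, in: Rational points (Bonn, 1983/1984), Vieweg, 1984, 203--227.

\bibitem{flm} A. Freire, A. Lopes, R. Ma\~n\'e, \emph{An invariant measure for rational maps}, Bol. Soc. Brasil. Mat. 14 (1983), 45--62.

\bibitem{gtz} D. Ghioca, T. J. Tucker, M. E. Zieve, \emph{Intersections of polynomial orbits, and a dynamical Mordell--Lang conjecture}, Invent. Math. 171 (2008), 463--483.

\bibitem{gtz2} D. Ghioca, T. J. Tucker, M. E. Zieve, \emph{Linear relations between polynomial orbits}, Duke Math. J. 161 (2012), 1379--1410.

\bibitem{kla} M. Klawe, \emph{Semidirect product of semigroups in relation to amenability, cancellation properties, and strong F{\o}lner conditions}, Pacific J. Math. 73 (1977), 91--106.

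\bibitem{lang} S. Lang, \emph{Integral points on curves}, Publ. Math. IH\'ES 6 (1960), 27--43.

\bibitem{lyu} M. Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems 3 (1983), 351--385.

\bibitem{lm} M. Lyubich, Y. Minsky, \emph{Laminations in holomorphic dynamics}, J. Differential Geom. 47 (1997), 17--94.

\bibitem{mil} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem{lat} J. Milnor, \emph{On Latt\`es maps}, in: Dynamics on the Riemann sphere, Eur. Math. Soc., 2006, 9--43.

\bibitem{mit} T. Mitchell, \emph{Constant functions and left invariant means on semigroups}, Trans. Amer. Math. Soc. 119 (1965), 244--261.

\bibitem{aol} F. Pakovich, \emph{Algebraic curves $A^{\circ l}(x)-U(y)=0$ and arithmetic of orbits of rational functions}, Mosc. Math. J. 20 (2020), 153--183.

\bibitem{amen} F. Pakovich, \emph{On amenable semigroups of rational functions}, Trans. Amer. Math. Soc. 375 (2022); arXiv:2008.12194.

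\bibitem{tame} F. Pakovich, \emph{Tame rational functions: decompositions of iterates and orbit intersections}, J. Eur. Math. Soc. 25 (2023); arXiv:2001.05818.

\bibitem{conj} F. Pakovich, \emph{Semigroups of rational functions: some problems and conjectures}, arXiv:2110.01507.

\bibitem{pat} A. L. T. Paterson, \emph{Amenability}, Mathematical Surveys and Monographs 29, Amer. Math. Soc., 1988.

\bibitem{ritt} J. F. Ritt, \emph{Permutable rational functions}, Trans. Amer. Math. Soc. 25 (1923), 399--448.

\bibitem{xie} J. Xie, \emph{The dynamical Mordell--Lang conjecture for polynomial endomorphisms of the affine plane}, Ast\'erisque 394 (2017).

\end{thebibliography}

\end{document}
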